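\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{ques}{Question}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cl}{Claim}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Exponentially many minimal disks in ellipsoids]{Exponentially many non planar free boundary minimal disks in ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every fixed $b>c$, we show that the number of non congruent embedded free boundary minimal disks in the ellipsoid with semi-axes $a,b,c$ grows at least exponentially as $a\to\infty$. The disks have no symmetry. They are stacks of up to $\kappa a$ copies of the smallest planar section, joined by half necks. The positions of the necks obey a Frenkel--Kontorova equation whose potential comes from the Riemann map of the section, and we prove that its kinks are pinned for every ellipse other than the circle.
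\end{abstract}

\maketitle

Fix $b\geq c>0$, write the points of $\R^3=\C\times\R$ as $(w,h)$, and consider for $a\geq b$ the ellipsoid
$$\E_a=\Big\{Q(w)+\frac{h^2}{a^2}=1\Big\},\qquad Q(w)=\la\sigma w,w\ra,\quad \sigma=\mathrm{diag}(b^{-2},c^{-2}).$$
The coordinate planes cut $\E_a$ along three simple closed geodesics. Suitable ellipsoids carry as many further simple closed geodesics as one wishes \cite{Vi}, but all of them are orbits of an integrable flow. We are concerned with the two-dimensional counterpart of these curves, the free boundary minimal disks. These are the minimal disks inside $\E_a$ which meet $\E_a$ orthogonally along their boundary. The three planar sections are examples, the smallest being the ellipse $\Omega=\{Q<1\}$ in the plane $h=0$. In a ball there are only planar examples, by Nitsche's theorem \cite{Ni}. This led to the following question.

\begin{ques}[see \cite{DHKW}, p.~335]
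Can an ellipsoid contain an embedded free boundary minimal disk which is not planar?
\end{ques}

Petrides \cite{Pe23} answered it by optimizing combinations of two Steklov eigenvalues. For $b=c$, he found such disks in a family of ellipsoids with $a\to\infty$, and showed that they converge to $\Omega$ with multiplicity two. Haslhofer and Ketover \cite{HK} obtained one non planar disk for all $a\geq 2b$ by min-max. Schulz \cite{Sc} constructed a bounded number of further examples, all invariant under a half-turn, in elongated and in flattened ellipsoids. Sarnataro, Stryker, Wang and Zhou \cite{SSWZ} proved that every strictly convex body contains three embedded disks, a number which the planar sections of an ellipsoid already reach. Let $N(a,b,c)$ be the number of congruence classes of embedded non planar free boundary minimal disks in $\E_a$.

\begin{ques}
How fast does $N(a,b,c)$ grow with $a$?
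\end{ques}

It is suggested in \cite{Pe23} that $N$ is unbounded, because branches should bifurcate from a planar section, as they do for minimal spheres in the work of Bettiol and Piccione \cite{BP}. The relevant spectrum is computed in \cite{Pe25}, and the number of bifurcation values below $a$ is of order $a$. We show that there are far more solutions than this.

\begin{theo}\label{main}
Let $b\geq c>0$. There is $\kappa=\kappa(b,c)>0$ such that, for every integer $m\geq2$ and every $a\geq m/\kappa$, there is a non empty set $\mathcal S_{m,a}$ of embedded non planar free boundary minimal disks in $\E_a$ with the following properties.
\begin{enumerate}[(i)]
\item Each disk has $m$ sheets: its tangent plane is vertical along exactly $m-1$ arcs, and its area is $m(\pi bc+o(1))$, uniformly as $m/a\to0$.
\item For fixed $m$, these disks converge as varifolds to $\Omega$ with multiplicity $m$ as $a\to\infty$.
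\item If $b>c$, then $\mathcal S_{m,a}$ contains at least $\lfloor\kappa e^{\kappa m}\rfloor$ pairwise non congruent disks with trivial symmetry group.
\end{enumerate}
In particular, for every $b>c$ and all large $a$,
$$N(a,b,c)\geq e^{\kappa^2a/2}.$$
\end{theo}

The case $m=2$, $b=c$ gives the existence and convergence statements of \cite{Pe23}. We do not address the extremal property for Steklov eigenvalues proved there. In (iii), the ratio $b/c$ may be arbitrarily close to $1$.

\medskip

The proof is a gluing construction. Surfaces made of disks joined by half-catenoids were built in the ball by Folha, Pacard and Zolotareva \cite{FPZ}, Kapouleas and Wiygul \cite{KW}, and Carlotto, Schulz and Wiygul \cite{CSW}, using many necks and a large symmetry group. See also Kozyrev \cite{Ko} for exterior problems. Balancing necks by residues, without symmetry, goes back to Traizet \cite{Tr}. The idea that a long stack can be disordered is due to Chen and Traizet \cite{CT}, for periodic minimal surfaces. Here consecutive sheets are joined by a single half neck, and there are four things to establish:
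\begin{itemize}
\item[\textbf{(1)}] a stack solves the problem up to finitely many multipliers, with bounds independent of $m$;
\item[\textbf{(2)}] it is embedded;
\item[\textbf{(3)}] the multipliers vanish if the positions of the necks solve a difference equation;
\item[\textbf{(4)}] this equation has exponentially many solutions which survive small errors.
\end{itemize}

\textbf{(1)} and \textbf{(2)}: We work with free boundary harmonic maps on a strip, and glue alternately conformal and anticonformal parametrizations of $\Omega$. When $m$ is comparable to $a$, the necks do not shrink as $a\to\infty$, and their sizes differ by factors of order $m$. All estimates are therefore made relative to the size of the nearest neck. This is done in Section \ref{secstack}.

\medskip

\textbf{(3)}: Let $f:\mathbb D\to\Omega$ be the Riemann map with $f(0)=0$ and $f'(0)>0$. The function $V(x)=\log|f'(e^{ix})|$ is even and $\pi$-periodic. Put the $j$-th neck at $f((-1)^je^{ix_j})$. In Section \ref{secbalance} we show that, in the middle of a long stack, the force on this neck is proportional to
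\begin{equation}\label{chain}
\F_j(x)=\frac12\tan\frac{x_{j+1}-x_j}{2}+\frac12\tan\frac{x_{j-1}-x_j}{2}+V'(x_j),
\end{equation}
up to a small error.

\medskip

\textbf{(4)}: The equation $\F=0$ describes a Frenkel--Kontorova chain \cite{AL}. Its constant solutions $0$ and $\pi$ are zigzags along the major axis of $\Omega$, and a kink from $0$ to $\pi$ is a half twist of the stack. If a kink can be trapped between a strict subsolution and a strict supersolution, then kinks can be inserted at will, as in Angenent's work \cite{An}. This is impossible when kinks slide freely, as they do in some integrable chains. In Section \ref{secpin} we prove that they never slide here.

\begin{theo}\label{pin}
Let $b>c$. There are an integer $J\geq1$, numbers $0<\delta'<\delta<\pi/4$ and sequences $\underline x_j<\overline x_j$, $j\in\mathbb Z$, such that:
\begin{enumerate}[(i)]
\item the interval $[\underline x_j,\overline x_j]$ equals $[-\delta,\delta]$ for $j\leq-J$, equals $[\pi-\delta,\pi+\delta]$ for $j\geq J$, and lies in $[2\delta,\pi-2\delta]$ for $j=0$;
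\item $\overline x_{j\pm1}-\underline x_j\leq\pi-\delta'$, $\F_j(\underline x)\geq\delta'$ and $\F_j(\overline x)\leq-\delta'$ for all $j$.
\end{enumerate}
\end{theo}

The proof continues the stable and unstable manifolds to complex angles. This idea is due to Ushiki \cite{Us}, whose theorem concerns entire maps. It does not apply here, because $V'$ has branch points. We use one of the corresponding branch cuts as the obstruction.

\medskip

Two points remain open. We prove no upper bound for $N$, although we expect $\log N$ to be of order $a$ when $b>c$. For $b=c$ we only obtain $N\geq\lfloor\kappa a\rfloor-1$. In that case $V$ is constant, and we expect the growth to be linear.

\section{Stacks of ellipses}\label{secstack}

\subsection{Notations and preliminaries}

Let $M$ be the strip $\{z=s+it\,;\,|t|\leq\pi/2\}$ completed by the points $s=\pm\infty$. With the charts $e^{\mp z}$, it is a closed conformal disk. We write $\Delta=\partial_s^2+\partial_t^2$, $\partial_n$ for the outward derivative, and $u\wedge v=\la iu,v\ra$. We look for harmonic maps $\Phi=(w,h):M\to\C\times\R$ such that, on $\partial M$,
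\begin{equation}\label{bc}
Q(w)+\frac{h^2}{a^2}=1,\qquad\sigma w\wedge\partial_nw=0,\qquad\partial_nh=\frac{\lambda h}{a^2},\qquad\text{where }\lambda=\frac{\la w,\partial_nw\ra}{Q(w)}.
\end{equation}
This says that $\Phi(\partial M)\subset\E_a$ and that $\partial_n\Phi$ is normal to $\E_a$. It implies that the Hopf differential $H\,dz^2$, where
$$H=w_z\overline{w_{\bar z}}+h_z^2,$$
is real on $\partial M$. If $\Phi$ is harmonic, $H\,dz^2$ is also holomorphic on a disk, so it vanishes and $\Phi$ is conformal. Solutions of class $C^{2,1/2}$ are smooth, and they map the interior of $M$ inside $\E_a$ by the maximum principle. Hence a harmonic embedding satisfying \eqref{bc} parametrizes a free boundary minimal disk.

The holomorphic vector fields of $M$ tangent to $\partial M$ are the $X\partial_z$ with $X\in\g=\mathrm{span}_\R\{1,ie^z,ie^{-z}\}$. For $W:M\to\C$ we write $dW(X)=XW_z+\overline XW_{\bar z}$ and
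$$\mathcal L_W\xi=\Big(\Delta\xi,\ \ 2\la\sigma W,\xi\ra|_{\partial M},\ \ (\sigma W\wedge\partial_n\xi+\sigma\xi\wedge\partial_nW)|_{\partial M}\Big).$$
Suppose that $W\neq0$ on $\partial M$. In the frame $(\sigma W,i\sigma W)$, the boundary conditions are those of Dirichlet and Neumann up to lower order terms, and they come from a symmetric bilinear form. So Schauder estimates apply, and $\mathcal L_W$ is Fredholm of index $0$.

Now let $W:M\to\overline\Omega$ be a conformal or anticonformal diffeomorphism, so that $\partial_nW=\lambda\sigma W$ with $\lambda>0$. Every $Z\in dW(\g)$ satisfies $\mathcal L_WZ=0$. On $\partial M$ we have
\begin{equation}\label{green}
\la\partial_n\xi,Z\ra-\la\xi,\partial_nZ\ra=\la\partial_n\xi-\lambda\sigma\xi,Z\ra-\la\xi,\partial_nZ-\lambda\sigma Z\ra .
\end{equation}
Since $Z$ is tangent and $\partial_nZ-\lambda\sigma Z$ is normal to $\partial\Omega$, this expression is controlled pointwise by the two boundary components of $\mathcal L_W\xi$.

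\begin{cl}\label{kernel}
Let $W$ be as above, $Z\in dW(\g)$, and let $\chi\geq0$ be a non zero smooth function with compact support in the strip. If $\xi$ is a bounded solution of $\mathcal L_W\xi=(\chi Z,0,0)$ on the strip, then $Z=0$ and $\xi\in dW(\g)$.
\end{cl}

\begin{proof}
Points have zero capacity, so $\xi$ extends to a smooth solution on $M$. Green's formula and \eqref{green} give $\int\chi|Z|^2=0$. Say $W$ is holomorphic. The linearized Hopf differential $W_z\overline{\xi_{\bar z}}\,dz^2$ is holomorphic. It is real on $\partial M$ because
$$\la W_s,\partial_n\xi\ra+\la\partial_nW,\xi_s\ra=\lambda\la W_s,\sigma\xi\ra-\lambda\la\sigma W_s,\xi\ra=0.$$
So it vanishes. Then $\xi$ is holomorphic and tangent to $\partial\Omega$, that is, $\xi\in dW(\g)$.
\end{proof}

\subsection{The approximate solution}

Let $\delta'$ be given by Theorem \ref{pin} if $b>c$, and $\delta'=1$ if $b=c$. The constants $0<L_1<L_2$ will be fixed in Subsection \ref{subvert}. A stack with $m$ sheets depends on the following parameters:
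\begin{itemize}
\item angles $x_1,\dots,x_{m-1}$ with $|x_{j+1}-x_j|\leq\pi-\delta'$;
\item numbers $L\in[L_1,L_2]$, $\omega\in[-2,1]$ and $\theta_1,\dots,\theta_{m-1}\in[\frac12,2]$;
\item a profile $\hat\tau$ in the compact convex set $\mathcal T$ of non negative $(\hat\tau_1,\dots,\hat\tau_{m-1})$ such that
$$\sum\hat\tau_j=m,\qquad\frac{\hat\tau_j}{j}\leq\frac{2\hat\tau_i}{i}\quad\text{and}\quad\frac{\hat\tau_i}{m-i}\leq\frac{2\hat\tau_j}{m-j}\quad\text{for }i\leq j.$$
\end{itemize}
From now on, constants depend only on $b$ and $c$. The symbol $o(1)$ denotes a quantity which tends to $0$ as $m/a\to0$, uniformly in $m$, in the parameters and in the indices. We always assume that $m/a$ is small.

The definition of $\mathcal T$ gives $\hat\tau_j\geq\frac{\min(j,m-j)}{2m}\max\hat\tau$. Summing in $j$, we obtain
\begin{equation}\label{profile}
\frac{\min(j,m-j)}{2m}\leq\hat\tau_j\leq11,\qquad\text{and also}\quad\hat\tau_{j\pm1}\leq4\hat\tau_j.
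\end{equation}
The sizes of the necks are
$$\tau_j=\eps\hat\tau_j,\qquad\eps=\exp(-La^2/m^2),\qquad\tau_0=\tau_m=0.$$
Set $x_0=x_1$, $x_m=x_{m-1}$, $\phi_j=j\pi+x_j$, $\zeta_j=e^{i\phi_j}$ and $P_j=f(\zeta_j)$. Let $N_j$ be the outward unit normal of $\Omega$ at $P_j$, and $T_j=iN_j$. Set
$$\gamma_j=\frac{\phi_j-\phi_{j-1}}2,\qquad\alpha_j=2|f'(\zeta_j)|\sin\gamma_j,\qquad\beta_j=2|f'(\zeta_j)|\sin\gamma_{j+1}.$$
We define lengths $\ell_j=2\log(1/\tau_j)+O(1)$, centres $s_j$ and heights $h_j$ by
\begin{equation}\label{lengths}
4\alpha_j\beta_je^{-\ell_j}=\theta_j\tau_j^2,\qquad s_{j+1}-s_j=\ell_j,\qquad h_{j+1}-h_j=\tau_j\ell_j,
\end{equation}
with $s_1=0$ and $h_1=\omega\sum\tau_j\ell_j$. Then $|h_j|\leq Cm\eps\log(1/\eps)$, so that
\begin{equation}\label{hsize}
\frac{|h_j|}{a^2}\leq\frac{C\eps}{m}\leq C\min_{0<i<m}\tau_i\qquad\text{and}\qquad\frac{|h_j|}a=o(1).
\end{equation}

Put $\bar s_j=(s_j+s_{j+1})/2$, $\bar s_0=-\infty$ and $\bar s_m=+\infty$. The $j$-th sheet is $M_j=\{\bar s_{j-1}\leq s\leq\bar s_j\}$. We give $M$ a conformal metric which is $|dz|^2$ for $s_1-2\leq s\leq s_m+2$ and is closed off by two fixed smooth caps, even in $t$. Its geometry is uniformly bounded. Let $d(s)=\min_j|s-s_j|$ on $[s_1,s_m]$, and $d=0$ elsewhere. Let $\rho(s)$ equal $\tau_j$ at $\bar s_j$ for $0<j<m$, be affine between these points, and be constant beyond them. Then $\rho$ is comparable to $\tau_j$ on $M_j\cup M_{j+1}$, we have $\rho\leq Ce^{-d}$, and $e^{-d}$ is comparable to $\rho$ near $\bar s_j$. For a weight $\varpi$ we use the norms
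$$\|u\|_{k,\varpi}=\sup_p\ \varpi(p)^{-1}\|u\|_{C^{k,1/2}(B_1(p))}.$$

For odd $j$ set
$$W_j(z)=f\Big(\zeta_{j-1}\,\frac{1+ie^{i\gamma_j}e^{z-s_j}}{1+ie^{-i\gamma_j}e^{z-s_j}}\Big),$$
and for even $j$ replace $z$ by $\bar z$. This is a conformal or anticonformal diffeomorphism $M\to\overline\Omega$ which sends $-\infty$ to $P_{j-1}$ and $+\infty$ to $P_j$. Let
$$W=\sum_{j=1}^mW_j-\sum_{j=1}^{m-1}P_j.$$
Each $W_j$ tends to its limits like $e^{-|s-s_j|}$. Hence, with all derivatives, $\nabla W=O(e^{-d})$, and $W=W_1+O(\rho^2)$ for $s\leq s_1$, $W=W_m+O(\rho^2)$ for $s\geq s_m$. On $[s_j,s_{j+1}]$,
\begin{equation}\label{neck}
\begin{split}
W&=W_j+W_{j+1}-P_j+O(\rho^2)\\
&=P_j-\big(\alpha_je^{s_j-s}+\beta_je^{s-s_{j+1}}\big)e^{(-1)^jit}N_j+O(e^{-2d}).
\end{split}
\end{equation}
Let $u=W_j-P_j$ and $v=W_{j+1}-P_j$. On the boundary, each $W_i$ satisfies $Q(W_i)=1$ and $\sigma W_i\wedge\partial_nW_i=0$. Therefore, up to $O(\rho^2)$,
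$$Q(W)-1=2\la\sigma u,v\ra\qquad\text{and}\qquad\sigma W\wedge\partial_nW=\sigma u\wedge\partial_nv+\sigma v\wedge\partial_nu.$$
Both are $O(e^{-\ell_j})=O(\rho^2)$.

Finally, let $\bar h(s)$ be smooth and non decreasing, equal to $h_j$ for $|s-s_j|\leq1$, constant on the caps, and affine on $[s_j+2,s_{j+1}-2]$ with slope comparable to $\tau_j$. We take it with all derivatives $O(\rho)$, and depending continuously on the parameters. Set
$$\bar R=(1-\bar h^2/a^2)^{1/2},\qquad\bar w=\bar RW.$$
By \eqref{hsize}, $\bar R=1+o(1)$ and its derivatives are $O(\rho^2)$. So, with all derivatives,
\begin{equation}\label{error}
\Delta\bar w=O(\rho^2),\qquad Q(\bar w)+\bar h^2/a^2-1=O(\rho^2),\qquad\sigma\bar w\wedge\partial_n\bar w=O(\rho^2),
\end{equation}
the last two estimates holding on $\partial M$.

\subsection{Linear estimates}

Fix an even smooth function $\chi\geq0$ supported in $(-1,1)$ with $\pi\int\chi=1$. Set $\chi_j=\chi(s-s_j)$ and $\bar\chi_j=\chi(s-\bar s_j)$. Let
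$$\g_1=\mathrm{span}\{1,ie^{s_1-z}\},\qquad\g_m=\mathrm{span}\{1,ie^{z-s_m}\},\qquad\g_j=\R\ \text{ for }1<j<m.$$
The space $\mathcal Z_j=dW_j(\g_j)$ consists of the elements of $dW_j(\g)$ which vanish at each end of the strip that leads to a neck. We give it the norm of $L^2(\chi_j)$, and we impose the constraints
\begin{equation}\label{constraints}
\int\bar\chi_j\la\xi,T_j\ra=0\quad(0<j<m),\qquad\int\chi_j\la\xi,Z\ra=0\quad(1\leq j\leq m,\ Z\in\mathcal Z_j).
\end{equation}

\begin{cl}\label{linw}
For all data $(F,G_1,G_2)$ there are unique $\xi$ satisfying \eqref{constraints}, $\mu_j\in\R$ and $Z_j\in\mathcal Z_j$ such that
$$\mathcal L_{\bar w}\xi=\Big(F+\sum\mu_j\bar\chi_jT_j+\sum\chi_jZ_j,\ G_1,\ G_2\Big).$$
Moreover, $\|\xi\|_{2,\rho^{7/4}}\leq o(1)\big(\|F\|_{0,\rho^2}+\|G_1\|_{2,\rho^2}+\|G_2\|_{1,\rho^2}\big)$.
\end{cl}

\begin{proof}
There are as many multipliers as constraints, so the problem has index $0$ and it is enough to prove the estimate. If it fails, there is a sequence with $m/a\to0$, bounded data and $\|\xi\|_{2,\rho^{7/4}}=1$. Take a point $p\in M_k$ where the supremum defining this norm is at least $1/2$. Set $\tau=\rho(p)$ and divide everything by $\tau^{7/4}$. On $M_{k-1}\cup M_k\cup M_{k+1}$, the function $\xi$ is now bounded in $C^{2,1/2}$, hence the multipliers are bounded. The data are $O(\tau^{1/4})$ and the lengths are $O(\ell)$, where $\ell=\log(1/\tau)$.

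\medskip
\textbf{Step 1:} Let $j\in\{k-1,k\}$ be the index of a neck, and $u(s)=\frac1\pi\int\la\xi,T_j\ra\,dt$. Then $\mu_j=o(1)$, and $|u|\leq o(1)+Ce^{-d}$ on $[s_j,s_{j+1}]$.

Choose $Z\in dW_j(\g)$ with $Z(+\infty)=T_j$ and $Z(-\infty)=0$, orthogonal to $\mathcal Z_j$ in $L^2(\chi_j)$. On $M_j$ we have $\bar w=\bar R(s_j)W_j+O(\tau)$. So on $\{\bar s_{j-1}+1\leq s\leq\bar s_j-1\}$,
$$\mathcal L_{W_j}\xi=(\chi_jZ_j,0,0)+O(\tau^{1/4}).$$
We apply Green's formula to $\xi$ and $Z$ on this set and use \eqref{green}. With derivatives, $Z=T_j+O(\tau)$ on the right side of the set, and $Z=O(\tau)$ on its left side if there is one. We get $u'(\bar s_j-1)=O(\ell\tau^{1/4})$. The same argument on $M_{j+1}$ gives $u'(\bar s_j+1)=O(\ell\tau^{1/4})$.

On $[s_j,s_{j+1}]$, the last boundary condition and \eqref{neck} give $\la\partial_n\xi,T_j\ra=O(e^{-d}+\tau^{1/4})$. Thus
$$u''=\mu_j\bar\chi_j+O(e^{-d}+\tau^{1/4}).$$
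It follows that $\mu_j=O(\ell\tau^{1/4})$ and $u'=O(e^{-d}+\ell\tau^{1/4})$. Since $\int\bar\chi_ju=0$, we get $u=O(e^{-d}+\ell^2\tau^{1/4})$.

\medskip
\textbf{Step 2:} Along a subsequence, $\xi\to0$ in $C^2$ on sets at bounded distance from $p$.

If $d(p)$ is bounded, we translate by $s_k$ and pass to the limit. By Claim \ref{kernel}, the limit of $\xi$ lies in $dW_k(\g)$. By Step 1 it lies in $\mathcal Z_k$, and by \eqref{constraints} it is zero.

If $d(p)\to\infty$, we translate by $s(p)$. The limit is bounded and harmonic on the strip. Its $N_j$ component satisfies the Dirichlet condition and its $T_j$ component satisfies the Neumann condition. So it is a constant multiple of $T_j$, which is zero by Step 1.

\medskip
By Step 2, the multipliers supported near $p$ tend to $0$. Schauder estimates then give $\|\xi\|_{C^{2,1/2}(B_1(p))}\to0$, a contradiction.
\end{proof}

\begin{cl}\label{linh}
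For all data $(F,G)$ there are unique $\eta$ and $\nu_j\in\R$ such that
$$\Delta\eta=F+\sum\nu_j\chi_j,\qquad\partial_n\eta=G,\qquad\int\chi_j\eta=0\quad(1\leq j\leq m).$$
Moreover, $\|\eta\|_{2,\rho}\leq C\big(\|F\|_{0,\rho e^{-d}}+\|G\|_{1,\rho e^{-d}}\big)$.
\end{cl}

\begin{proof}
We argue in the same way, with $\|\eta\|_{2,\rho}=1$ and data tending to $0$, and we divide by $\rho(p)$. Around each of $s_{k-1},s_k,s_{k+1}$, the limit is a bounded solution of $\Delta\eta=\nu\chi$ with the Neumann condition. So $\nu=0$ and the limit is a constant, which is zero by the constraint. Between two of these centres, the mean $u(s)$ of $\eta$ satisfies $u''=o(1)e^{-d}$, and it is $o(1)$ at both ends. The Green function of the interval is at most $d$, so $u=o(1)$ throughout. Hence the limit around $p$ is zero also when $d(p)\to\infty$, and we conclude as before.
\end{proof}

\subsection{Solving up to multipliers}

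\begin{prop}\label{solve}
There is a map $\Phi=(w,h)=(\bar w+\xi,\bar h+\eta)$, depending continuously on the parameters, which satisfies \eqref{bc} and
$$\Delta w=\sum\mu_j\bar\chi_jT_j+\sum\chi_jZ_j,\qquad\Delta h=\sum\nu_j\chi_j.$$
It satisfies $\|\xi\|_{2,\rho^{7/4}}\leq1$ and $\|\eta\|_{2,\rho}\leq C_0$, and it is the only solution with these bounds and with the constraints of Claims \ref{linw} and \ref{linh}. Moreover, $\lambda=O(e^{-d})$ and $|\mu_j|+|Z_j|=O(\rho^{7/4})$. On $[s_j,s_{j+1}]$,
\begin{equation}\label{gradh}
\nabla h=(\tau_j^*,0)+O(\rho e^{-d/2}),\qquad\text{where }\ \tau_j^*:=\frac1\pi\int_{s=\bar s_j}h_s\,dt=\tau_j(1+o(1)).
\end{equation}
\end{prop}

\begin{proof}
Given $(\xi,\eta)$ with the stated bounds, we define a new $\xi$ by Claim \ref{linw} with
\begin{gather*}
F=-\Delta\bar w,\qquad G_1=1-Q(\bar w)-Q(\xi)-\frac{(\bar h+\eta)^2}{a^2},\\
G_2=-\sigma\bar w\wedge\partial_n\bar w-\sigma\xi\wedge\partial_n\xi .
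\end{gather*}
We define a new $\eta$ by Claim \ref{linh} with $F=-\Delta\bar h$ and $G=\lambda(\bar h+\eta)/a^2$, where $\lambda$ is computed from $\bar w+\xi$. Fixed points are the solutions we want.

By \eqref{error} and \eqref{hsize}, the data for $\xi$ are bounded and Lipschitz in the norms with weight $\rho^2$. So the new $\xi$ has size and Lipschitz constant $o(1)$. Since $\|\lambda\|_{1,e^{-d}}\leq C$, the data for $\eta$ have norm at most $C+CC_0/a^2$. Their Lipschitz constant is $O(a^{-2})$ in $\eta$ and $O(\eps^{3/4})$ in $\xi$. For $C_0$ large we therefore have a contraction. Its coefficients, and hence its fixed point, depend continuously on the parameters. The bounds on the multipliers follow from the equation.

On $[s_j,s_{j+1}]$, the mean $u(s)$ of $h$ satisfies $u''=O(\rho e^{-d})$ and $u(s_{j+1})-u(s_j)=\tau_j\ell_j+O(\rho)$. Hence $u'=\tau_j^*+O(\rho e^{-d})$ and $\tau_j^*=\tau_j(1+O(1/\ell_j))$. The function $h_t=O(\rho)$ is harmonic where $d\geq1$, and its boundary values are $O(\rho e^{-d})$ in $C^{1,1/2}$. The barriers $e^{\pm s/2}\cos(t/2)$ and Schauder estimates give $|h_t|+|\nabla h_t|=O(\rho e^{-d/2})$. This proves \eqref{gradh}.
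\end{proof}

\subsection{The stacks are embedded}

\begin{prop}\label{embed}
The map $\Phi$ is an embedding, and its image is not planar. Its tangent plane is vertical along exactly $m-1$ arcs. If these are ordered by height, the $j$-th one lies over an $o(1)$ neighbourhood of $P_j$. The area of $\Phi$ is $m(|\Omega|+o(1))$. For fixed $m$, its image converges as a varifold to $\Omega$ with multiplicity $m$ as $a\to\infty$.
\end{prop}

\begin{proof}
Suppose that $h(p)=h(p')$. We have $h=\bar h+O(\rho)$, where $\bar h$ is monotone with slope at least $\rho/C$ on $\{d\geq2\}$. So $p$ and $p'$ are at bounded distance. It is therefore enough to show that, along any sequence with $m/a\to0$ and any points $p$, the map $\Phi$ is eventually an embedding on balls of fixed radius around $p$.

If $d(p)$ is bounded, then $w$ converges in $C^2$ near $p$ to a diffeomorphism $W_j$. If $d(p)\to\infty$, we translate the source and the target, divide $w$ by $\alpha_je^{s_j-s(p)}+\beta_je^{s(p)-s_{j+1}}$, and divide $h$ by $\tau_j$. Since $\rho^{7/4}=o(e^{-d})$, \eqref{neck} and \eqref{gradh} show that a subsequence converges in $C^1$ to
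$$(s,t)\mapsto\Big(-\big(Ae^{-s}+(1-A)e^s\big)e^{\pm it}N_j,\ s\Big),\qquad0\leq A\leq1.$$
This is an embedding, which proves the first assertion.

The horizontal part converges in $C^2$. The Jacobian of its limit vanishes only when $0<A<1$, that is, when $p$ stays at bounded distance from $\bar s_j$. It then vanishes transversally along one segment. This gives the $m-1$ arcs. The tangent plane is not vertical elsewhere, so the image is not planar.

Finally, $\nabla\Phi=O(e^{-d})$, so $M_j\cap\{d\geq D\}$ has area $O(e^{-2D})$. On $M_j\cap\{d\leq D\}$ we have $\Phi=(W_j,h_j)+o(1)$ in $C^1$. For fixed $m$ we have $h_j\to0$. The last two assertions follow.
\end{proof}

\section{Balancing of the necks}\label{secbalance}

\subsection{Vertical balancing}\label{subvert}

Define $\Lambda_j$ and $h_j^*$ by
$$\Lambda_j=\int_{\partial M\cap M_j}\lambda,\qquad\Lambda_jh_j^*=\int_{\partial M\cap M_j}\lambda h.$$
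Since $\lambda=O(e^{-d})$ and $\int_{\partial\Omega}|\sigma w|^{-1}=2|\Omega|$, we have $\Lambda_j=2|\Omega|+o(1)$ and $h_j^*=h_j+O(\rho)$. In particular,
$$h_{j+1}^*-h_j^*=\tau_j\ell_j(1+o(1))>0.$$
With $\tau_0^*=\tau_m^*=0$, the divergence theorem on $M_j$ gives
\begin{equation}\label{flux}
\nu_j=\pi(\tau_j^*-\tau_{j-1}^*)+\Lambda_jh_j^*/a^2.
\end{equation}
Set
$$\hat h=\frac{\sum\Lambda_jh_j^*}{\sum\Lambda_j},\qquad\tilde\tau_j=\frac1{\pi a^2}\sum_{i\leq j}\Lambda_i(\hat h-h_i^*),\qquad\tau_j'=\frac{\tau_j}{\tau_j^*}\,\tilde\tau_j.$$
By \eqref{flux}, if $\hat h=0$ and $\tau'=\tau$, then all the $\nu_j$ vanish.

\begin{cl}\label{vertical}
We have $m\tau'/\sum\tau'_j\in\mathcal T$. We have $\hat h>0$ if $\omega=1$, and $\hat h<0$ if $\omega=-2$. One can fix $L_1,L_2$, depending only on $\Omega$, so that $\sum\tau_j'<\sum\tau_j$ if $L=L_1$, and $\sum\tau_j'>\sum\tau_j$ if $L=L_2$.
\end{cl}

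\begin{proof}
Since $h^*$ is increasing, $\tilde\tau_j/\sum_{i\leq j}\Lambda_i$ is positive and decreasing in $j$, and $\tilde\tau_j/\sum_{i>j}\Lambda_i$ is increasing. This gives the first assertion. For $\omega=1$ all the $h_j^*$ are positive, and for $\omega=-2$ they are all negative. Next,
$$\pi a^2\tilde\tau_j=\Big(\sum\Lambda_i\Big)^{-1}\sum_{i\leq j<k}\Lambda_i\Lambda_k(h_k^*-h_i^*).$$
We sum in $j$. Using $\sum_{i\leq l<k}(k-i)=ml(m-l)/2$ and $\tau_l\ell_l=2\tau_l\log(1/\eps)+O(\eps)$, we find
$$\frac{\sum\tau_j'}{\sum\tau_j}=(1+o(1))\,\frac{2|\Omega|L}{\pi}\cdot\frac1{m^3}\sum_ll(m-l)\hat\tau_l.$$
By \eqref{profile}, the last factor lies between two positive absolute constants.
\end{proof}

Suppose that all the $\nu_j$ vanish. By \eqref{flux} and \eqref{hsize},
\begin{gather*}
\tau_j^*-\tau_{j-1}^*=O(\eps/m),\\
\pi a^2(2\tau_j^*-\tau_{j-1}^*-\tau_{j+1}^*)=\Lambda_{j+1}h_{j+1}^*-\Lambda_jh_j^*=O(\tau_j\ell_j)+o(1)a^2\tau_j.
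\end{gather*}
Since $\ell_j\leq C(a^2/m^2+\log m)$, we obtain
\begin{equation}\label{ratios}
\begin{aligned}
\frac{2\tau_j-\tau_{j-1}-\tau_{j+1}}{\tau_j}&=O(1/m)+o(1)&&\text{for }0<j<m,\\
\frac{\tau_{j\pm1}}{\tau_j}&=1+O(1/m)+o(1)&&\text{for }m/5\leq j\leq4m/5.
\end{aligned}
\end{equation}

\subsection{The Hopf differential}

For $X\in\g$ let $I_X(s)=\re\int XH\,dt$. The function $XH$ is real on the boundary and tends to $0$ at $s=\pm\infty$. Hence
\begin{equation}\label{poho}
I_X'(s)=\frac12\int\la\Delta\Phi,d\Phi(X)\ra\,dt,\qquad I_X(\pm\infty)=0.
\end{equation}
Set $H_j=I_1(\bar s_j)$. By \eqref{neck}, \eqref{lengths} and \eqref{gradh}, on the segment $s=\bar s_j$ we have
\begin{equation}\label{hopf}
H=-\alpha_j\beta_je^{-\ell_j}+\tfrac14\tau_j^2+o(\tau_j^2)=\tfrac14\tau_j^2\big(1-\theta_j+o(1)\big).
\end{equation}
So $H_j>0$ if $\theta_j=\frac12$, and $H_j<0$ if $\theta_j=2$.

\begin{cl}\label{Z}
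If all the $\nu_j$ and $H_j$ vanish, then $Z_j=O(\rho^{11/4})$. If all the $\mu_j$ vanish as well, then all the $Z_j$ vanish.
\end{cl}

\begin{proof}
Let $X$ be one of the basis elements of $\g_j$ listed above, and integrate \eqref{poho} over $[\bar s_{j-1},\bar s_j]$. The values of $I_X$ at the ends are zero if $X=1$. Otherwise they are $O(\rho^3)$, since $X=O(\rho)$ and $H=O(\rho^2)$ at the neck. The terms containing $\mu$ are $O(\rho^{7/4}\cdot\rho)$. So
$$\int\chi_j\la Z_j,dw(X)\ra=O(\rho^{11/4}).$$
Since $dw(X)=dW_j(X)+o(1)$ on the support of $\chi_j$, the first assertion follows.

If $\mu=0$, the integral is exactly zero for $X=1$. Hence $Z_j=0$ for $1<j<m$. Now integrate \eqref{poho} over $\R$ with $X=ie^{s_1-z}$, which is $o(1)$ on the support of $\chi_m$. Together with the case $X=1$, this gives $|Z_1|\leq o(1)|Z_m|$. In the same way $|Z_m|\leq o(1)|Z_1|$, so both vanish.
\end{proof}

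\subsection{The horizontal force}

Let $B$ be a harmonic function on $\overline{\mathbb D}$ with
$$\partial_nB=\frac12-\frac{\pi|f'|}{2|\Omega|\,|\sigma f|}\quad\text{on }\partial\mathbb D.$$
It exists because the right-hand side has mean zero. Write $B'(\phi)=\frac{d}{d\phi}B(e^{i\phi})$.

\begin{prop}\label{force}
If all the $\nu_i$ and $H_i$ vanish, then
$$\frac{|f'(\zeta_j)|\,\mu_j}{\pi\tau_j^2}=V'(x_j)+\sum_\pm\frac{\tau_{j\pm1}}{2\tau_j}\tan\frac{x_{j\pm1}-x_j}2+\frac{2\tau_j-\tau_{j-1}-\tau_{j+1}}{\tau_j}B'(\phi_j)+o(1).$$
\end{prop}

\begin{proof}
We argue along a sequence with $m/a\to0$. After extraction, $\zeta_j$, $\zeta_{j\pm1}$ and $\tau_{j\pm1}/\tau_j$ converge, and we keep the same notation for limits. Changing $t$ into $-t$ if needed, we assume that $W_j$ is holomorphic. Write $P,T,\tau$ for $P_j,T_j,\tau_j$. Put $R=(1-h^2/a^2)^{1/2}$ and $v=w/R$. Then $v\in\partial\Omega$ on $\partial M$, $\nabla R=O(\tau^2)$ and $v=W+O(\tau^{7/4})$.

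Choose $X=X_0+iX_1e^{z-s_j}\in\g$ so that the vector field $Y$ defined by $Y\circ W_j=XW_j'$ satisfies
$$Y(P)=T,\qquad\re Y'(P)=0.$$
This is possible because $X=1$ gives $Y(P)=0$ and $Y'(P)=-1$. The field $Y$ is holomorphic near $\overline\Omega$ and tangent to $\partial\Omega$. Let $\tilde Y$ be the field defined in the same way from $W_{j+1}$, with $s$ reversed. The imaginary parts of $Y'(P)$ and $\tilde Y'(P)$ both equal the curvature of $\partial\Omega$ at $P$. So $Y-\tilde Y$ vanishes to second order at $P$. Set
$$\mathcal M(s)=\int\la w_s+iw_t,Y(v)\ra\,dt,\qquad\tilde{\mathcal M}(s)=\int\la w_s-iw_t,\tilde Y(v)\ra\,dt.$$

\textbf{Step 1:} For fixed $D\geq1$, and with a constant in $O$ independent of $D$,
\begin{equation}\label{transport}
\mu_j=\tilde{\mathcal M}(s_{j+1}-D)-\mathcal M(s_j+D)+O(\tau^2e^{-D/2})+o(\tau^2).
\end{equation}

Let $\Xi=2w_{\bar z}\overline{Y(v)}$, so that $\mathcal M=\int\re\Xi\,dt$. On the boundary, $w_t$ is normal to $\partial\Omega$ at $v$ and $v_s$ is tangent. Hence $\im\Xi=R_s\la v,iY(v)\ra$ there. Computing $\re(2\partial_z\Xi)$, we get
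$$\mathcal M'=\int\la\Delta w,Y(v)\ra\,dt+4\re\int w_{\bar z}\overline{Y'(v)v_{\bar z}}\,dt-\Big[R_s\la v,iY(v)\ra\Big]_{t=-\pi/2}^{t=\pi/2}.$$
We integrate over $[s_j+D,\bar s_j]$. The first term gives $\mu_j/2+O(\tau^{11/4})$. On this interval,
$$w_{\bar z}=O(\tau^{7/4}+\tau^2e^d),\qquad v_{\bar z}=w_{\bar z}/R+O(\tau^2),\qquad\re Y'(v)=O(e^{-d}).$$
So the second term gives $O(\tau^3)$. By \eqref{gradh}, the oscillation in $t$ of $R_s=-hh_s/(a^2R)$ is $O(\tau^2e^{-d/2})$, and $v=P+O(e^{-d})$. So the last term gives $O(\tau^2e^{-D/2})$. The same computation applies to $\tilde{\mathcal M}$ on $[\bar s_j,s_{j+1}-D]$.

It remains to compare the two quantities at $\bar s_j$. There $v-P$ and $\nabla w$ are $O(\tau)$, and $R_t=O(\tau^{5/2})$. Hence
$$\mathcal M(\bar s_j)-\tilde{\mathcal M}(\bar s_j)=2R(\bar s_j,0)\int\la iv_t,Y(v)\ra\,dt+o(\tau^2).$$
The $1$-form $\la i\,dv,Y(v)\ra$ vanishes along $\partial\Omega$. Its differential is $-2\re Y'$ times the area form, which is $O(\tau)$ at distance $O(\tau)$ from $P$. We integrate it on a curve of length $O(\tau)$ near $P$ with ends on $\partial\Omega$. By Stokes' theorem the result is $O(\tau^3)$. This proves \eqref{transport}.

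\medskip
\textbf{Step 2:} Along a subsequence, $(h-h_j)/\tau$ converges in $C^2_{loc}$ around $s_j$. In the coordinate $\zeta=f^{-1}\circ W_j$, its limit is
\begin{equation}\label{limitu}
u=-\log|\zeta-\zeta_j|+r\log|\zeta-\zeta_{j-1}|+(1-r)B(\zeta)+\mathrm{const},\qquad r=\lim\frac{\tau_{j-1}}{\tau_j}.
\end{equation}

Convergence follows from Proposition \ref{solve}. The limit $u$ is harmonic because $\nu_j=0$. By \eqref{bc} and \eqref{hsize}, $\partial_nu$ is a constant multiple of $|f'|/|\sigma f|$. By \eqref{gradh}, $u$ differs from the two logarithmic terms in \eqref{limitu} by a bounded function. This difference therefore solves a smooth Neumann problem on $\overline{\mathbb D}$. Each logarithm has normal derivative $1/2$. The vanishing of the total flux determines the constant multiple, and we get \eqref{limitu}.

\medskip
\textbf{Step 3:} View $u$ as a function of $w=f(\zeta)$, and let $\hat u=u+\log|w-P|$, which is smooth near $P$. Then
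$$\lim_{D\to\infty}\ \lim\ \tau^{-2}\mathcal M(s_j+D)=-\pi\,\partial_T\hat u(P).$$

At $s=s_j+D$, for fixed $D$, we have $Y(v)=Xw_z/\bar R(s_j)+O(\tau^{7/4})$ and $w_{\bar z}=O(\tau^{7/4})$. Thus
$$\mathcal M(s_j+D)=\frac2{\bar R(s_j)}\re\int X(H-h_z^2)\,dt+O(\tau^{7/2}).$$
Since $H_{j-1}=0$, we have $I_X(\bar s_{j-1})=O(\tau^3)$. Then \eqref{poho} and Claim \ref{Z} give $I_X(s_j+D)=O(\tau^{11/4})$. Therefore
$$\lim\tau^{-2}\mathcal M(s_j+D)=-2\im\int_\Gamma Yu_w^2\,dw,$$
where $\Gamma$ is the image under $W_j$ of the segment $s=s_j+D$. As $D\to\infty$, $\Gamma$ is asymptotic to a small clockwise half circle around $P$. Now
$$Yu_w^2=\frac{T}{4(w-P)^2}+\frac{\frac14Y'(P)-T\hat u_w(P)}{w-P}+O(1).$$
The ends of $\Gamma$ lie on $\partial\Omega$, along which $\im\frac T{w-P}$ extends continuously to $P$. So the double pole does not contribute in the limit. We have $\int_\Gamma\frac{dw}{w-P}\to-i\pi$ and $\re Y'(P)=0$. So the imaginary part of the integral tends to $\pi\re(T\hat u_w(P))=\frac\pi2\partial_T\hat u(P)$.

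\medskip
\textbf{Conclusion:} By \eqref{limitu},
$$|f'(\zeta_j)|\,\partial_T\hat u(P)=\frac12V'(\phi_j)+\frac r2\cot\frac{\phi_j-\phi_{j-1}}2+(1-r)B'(\phi_j),$$
and $\cot\frac{\phi_j-\phi_{j\pm1}}2=\tan\frac{x_{j\pm1}-x_j}2$. Reversing $s$ and $h$ turns $\tilde{\mathcal M}$ into $-\mathcal M$. So Steps 2 and 3 apply to $-\tilde{\mathcal M}$, with $j-1$ replaced by $j+1$. Inserting both limits in \eqref{transport} and letting $D\to\infty$ proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\subsubsection{A fixed point}
Let $\mathcal B$ be a product of closed intervals consisting of admissible angles $x$. We define a continuous self-map of the compact convex set of parameters with $x\in\mathcal B$. It replaces $\hat\tau$ by $m\tau'/\sum\tau_j'$. To $L$, $\omega$, $\theta_j$ and $x_j$ it adds respectively
$$-\log\frac{\sum\tau_j'}{\sum\tau_j},\qquad-\hat h,\qquad H_j,\qquad\mu_j,$$
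and then projects each result back on its interval. By Brouwer's theorem there is a fixed point.

By Claim \ref{vertical} and \eqref{hopf}, the first three increments point strictly inward at the ends of their intervals. So they vanish at the fixed point. Hence $\tau'=\tau$, and all the $\nu_j$ and $H_j$ are zero. Moreover, $\mu_j>0$ is only possible if $x_j$ is the upper end of its interval, and $\mu_j<0$ only if it is the lower end. If we show that $\mu=0$, then $\Phi$ is harmonic by Claim \ref{Z}. By Proposition \ref{embed}, it then parametrizes a disk satisfying (i) and (ii).

\subsubsection{Symmetric stacks}
Take $\mathcal B=\{0\}$. Then $W_j(\bar z)=\overline{W_j(z)}$ and $T_j=\pm i$. By the uniqueness in Proposition \ref{solve}, $w(\bar z)=\overline{w(z)}$, which forces $\mu=0$. This gives one disk for every $m\geq2$ and all $b\geq c$.

\subsubsection{Twisted stacks}
Let $b>c$, let $m$ be large, and put $n=\lfloor m/(8J+4)\rfloor-1$. Choose $n$ consecutive blocks of $2J+1$ indices in $(m/4,m/2)$. To each non zero word in $\{0,1\}^n$ we associate a box $\mathcal B$ as follows. We start with the interval $[-\delta,\delta]$ and repeat the current interval, except on the blocks carrying the letter $1$. On such a block we insert the intervals of Theorem \ref{pin} with $|j|\leq J$, translated by the current multiple of $\pi$. Any three consecutive intervals of $\mathcal B$ are translates, by a multiple of $\pi$, of three consecutive intervals of Theorem \ref{pin}. So the ends of $\mathcal B$, still denoted by $\underline x$ and $\overline x$, satisfy Theorem \ref{pin}(ii).

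Suppose that $\mu_j>0$ at the fixed point, so that $x_j=\overline x_j$. The right-hand side in Proposition \ref{force} does not decrease if we replace $x_{j\pm1}$ by $\overline x_{j\pm1}$. After this replacement, either both tangents vanish, or $m/5\leq j\leq4m/5$. In both cases \eqref{ratios} bounds the right-hand side by
$$\F_j(\overline x)+O(1/m)+o(1).$$
This is negative if $m\geq m_0$ and $m/a$ is small, a contradiction. The case $\mu_j<0$ is symmetric. So each word gives a disk.

\subsubsection{Congruence and symmetry}
An isometry of $\R^3$ which maps one of these disks to another preserves $\E_a$. Indeed, $\E_a$ and its image are tangent along the boundary curve of the second disk. Let $\mathsf Q$ and $\mathsf Q'$ be their $4\times4$ matrices. The points of this curve, in homogeneous coordinates, are eigenvectors of $\mathsf Q^{-1}\mathsf Q'$, and by continuity they have the same eigenvalue. They span $\R^4$, since a minimal disk with planar boundary is planar. So $\mathsf Q'$ is a multiple of $\mathsf Q$.

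Since $a>b>c$, the isometry only changes the signs of the coordinates. It maps the arcs of Proposition \ref{embed} to arcs, and it preserves the distance from their angles to $\pi\mathbb Z$. Up to $o(1)$, this distance is at least $2\delta$ at the centre of a block with letter $1$. It is at most $\delta$ at the centre of a block with letter $0$, and for all $j\geq m/2$. The words are non zero, so the isometry cannot reverse $h$, which would exchange $j$ and $m-j$. Hence the two words coincide.

If the two disks are the same, the isometry fixes every $P_j$ up to $o(1)$. The point $P_1$ is away from the minor axis of $\Omega$, and some $P_j$ is away from the major axis. So the isometry is the identity.

We have found $2^n-1$ non congruent disks with trivial symmetry group for $m\geq m_0$. This gives (iii) if $\kappa$ is small enough, the bound being $0$ for $m<m_0$. The last assertion of the theorem follows by taking $m=\lfloor\kappa a\rfloor$. \qed

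\section{Pinning of the chain}\label{secpin}

\subsection{Notations and preliminaries}

In this section $b>c$. Scaling changes $V$ by a constant, so we assume that $b=\cosh\gamma$ and $c=\sinh\gamma$. Let $k$ and $\mathbf K$ be the elliptic modulus and the quarter period of nome $q=e^{-4\gamma}$, and let $r=\sqrt k$. Schwarz's formula for the Riemann map (see \cite{KS}) reads
$$f(\zeta)=\sin u,\qquad\zeta=r\,\mathrm{sn}(2\mathbf Ku/\pi).$$
The map $u\mapsto\zeta$ sends the rectangle $|\re u|<\pi/2$, $0<\im u<2\gamma$ conformally onto the upper half plane. It sends $[0,\pi/2]$ to $[0,r]$, $[0,i\gamma]$ to $[0,i]$, and the line $\im u=\gamma$ to the unit circle. The translation $u\mapsto u-2i\gamma$ corresponds to $\zeta\mapsto1/\zeta$. By reflection, $f$ extends conformally to the plane slit along the real half lines $|\zeta|\geq1/r$. Jacobi's products for $\mathrm{cn}$ and $\mathrm{dn}$ \cite[\S22.5]{WW} give
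\begin{equation}\label{product}
\frac1{f'(\zeta)}=C\prod_{n\geq1}\frac{1+2q^n\cos2u+q^{2n}}{(1-2q^{2n-1}\cos2u+q^{4n-2})^2},\qquad C>0.
\end{equation}

Let $\Hh=\{\re\zeta>0\}$ and $\D=\Hh\setminus\big((0,r]\cup[1/r,\infty)\big)$. On $\D$ define
$$A(\zeta)=\zeta^{-2}f'(\zeta)f'(1/\zeta),\quad G=\frac{A'}A,\quad E(\zeta_-,\zeta,\zeta_+)=\frac2{\zeta+\zeta_-}+\frac2{\zeta+\zeta_+}+G(\zeta).$$
Since $V(x)=\frac12\log\big(f'(e^{ix})f'(e^{-ix})\big)$, we have, for $\zeta_j=e^{ix_j}$,
\begin{equation}\label{EF}
\zeta_jE(\zeta_{j-1},\zeta_j,\zeta_{j+1})=-2i\F_j(x).
\end{equation}
The equation $E=0$ is invariant under conjugation and under inversion of its three arguments. In the upper half plane,
\begin{equation}\label{Aformula}
A=-\cos u\,\cos(u-2i\gamma)\Big(\frac{du}{d\zeta}\Big)^2,\qquad\Big(\frac{du}{d\zeta}\Big)^2=\frac{C'}{(r^2-\zeta^2)(1-r^2\zeta^2)}.
\end{equation}
We use this formula to continue $G$ from the upper half plane to a neighbourhood of $[0,i]\cup[0,r)$.

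\begin{cl}\label{potential}
\begin{enumerate}[(a)]
\item $V''(0)<0<V''(\pi/2)$.
\item $G(iy)=ig(y)$ with $g$ real on $[0,1]$, $g(0)\neq0$, $g(1)=2$, and $yg(y)<2$ for $y<1$.
\item $\re G\geq0$ on $[0,r)$, and $(\zeta-r)G(\zeta)\to-\frac12$ as $\zeta\to r$.
\end{enumerate}
\end{cl}

\begin{proof}
Write $u=\vartheta+i\gamma$, and multiply \eqref{product} at $u$ and at $u-2i\gamma$. This expresses $1/(\zeta^2A)$ as a product of factors
$$1+2p\cos2\vartheta+p^2\qquad\text{and}\qquad(1-2p\cos2\vartheta+p^2)^{-2},\qquad\text{with }p=q^ne^{\pm2\gamma}\leq e^{-2\gamma}.$$
So $\log(\zeta^2A)$ has negative derivative with respect to $\cos2\vartheta\in[-1,\cosh2\gamma)$.

As $\zeta$ moves on the unit circle from $1$ to $i$, $\vartheta$ moves from $\pi/2$ to $0$ with non zero speed. This gives (a).

As $\zeta=iy$ moves from $0$ to $i$, $\cos2\vartheta$ decreases from $\cosh2\gamma$ to $1$, and its derivative vanishes only at $y=1$. The function $A(iy)$ is real, and $g=-\frac d{dy}\log|A(iy)|$. So $2/y-g$ is positive on $(0,1)$ and vanishes at $1$. By \eqref{Aformula}, $G(0)=i\tanh(2\gamma)\,u'(0)\neq0$. This gives (b).

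On $[0,r)$, $u$ is real and increasing, so $f'$ is increasing by \eqref{product}. Hence
$$|A|=f'(\zeta)^2\,\frac{|\cos(u-2i\gamma)|}{\cos u}=f'(\zeta)^2\sqrt{1+\frac{\sinh^22\gamma}{\cos^2u}}$$
is increasing, that is, $\re G\geq0$. Near $r$, \eqref{Aformula} shows that $\sqrt{r-\zeta}\,A$ is a non vanishing holomorphic function of $\sqrt{r-\zeta}$. This gives (c).
\end{proof}

\subsection{The invariant manifold is a graph over a half plane}

The graph transform below is in the spirit of the crossed mappings of Hubbard and Oberste-Vorth \cite{HO}.

\begin{cl}\label{root}
Let $K:\Hh\to\Hh$ be holomorphic and let $\zeta_+\in\Hh$. Then $\zeta\mapsto E(K(\zeta),\zeta,\zeta_+)$ has exactly one zero in $\D$, and this zero is simple.
\end{cl}

\begin{proof}
We deform $(K,\zeta_+,G)$ linearly to $(1,1,G_0)$, where
$$G_0=\frac{2\zeta}{r^2-\zeta^2}+\frac{2r^2\zeta}{1-r^2\zeta^2}.$$
The function $G_0$ has the same symmetries as $G$. It is imaginary on $[0,i]$ and non negative on $[0,r)$, and it has residue $-1$ at $r$.

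Zeros with $|\zeta|\leq1$ cannot approach $\partial\D$ during the deformation. Near $r$, the last term of $E$ tends to infinity while the others stay bounded. Near the rest of the boundary, the real part of the last term has non negative lower limit by Claim \ref{potential}. The first term has positive real part, and $\re\frac2{\zeta+\zeta_+}$ is bounded below by a positive constant. By inversion, zeros with $|\zeta|\geq1$ also stay in a compact subset of $\D$. So the number of zeros is constant.

At the end of the deformation the function is $\frac4{\zeta+1}+G_0$. Its residues add up to zero, so its numerator has degree at most $3$. It vanishes at $1$. It changes sign on $(-r,0)$, so it vanishes at a point of this interval and at the inverse of this point. Only the zero $1$ lies in $\D$.
\end{proof}

\begin{cl}\label{graph}
There is an injective holomorphic map $K:\Hh\to\D$, commuting with conjugation and inversion, such that $K(1)=1$, $0<K'(1)<1$ and
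\begin{equation}\label{Keq}
E\big(K(K(\zeta)),K(\zeta),\zeta\big)=0\qquad\text{for all }\zeta\in\Hh.
\end{equation}
It maps $\mathcal Q=\{\zeta\in\Hh\,;\,|\zeta|\leq1,\ \im\zeta\geq0\}$ into itself.
\end{cl}

\begin{proof}
Consider the holomorphic self-maps of $\Hh$ which fix $1$ and commute with the two symmetries. After a Cayley transform, they are the odd real self-maps of the disk. These form a compact convex set for locally uniform convergence. For such a map $K$, let $\tilde K(\zeta_+)$ be the zero given by Claim \ref{root}. Since the zero is unique and simple, $\tilde K$ belongs to the same set and depends continuously on $K$. The Schauder--Tychonoff theorem gives a fixed point, which solves \eqref{Keq}.

Equation \eqref{Keq} determines $\zeta$ from $K(\zeta)$, so $K$ is injective. Differentiating it at $1$, with the help of \eqref{EF}, gives
$$K'(1)^2+1=(2-4V''(0))K'(1).$$
So $K'(1)>0$, and $K'(1)<1$ by the Schwarz lemma. Being injective and symmetric, $K$ preserves the real axis, the unit circle and the complement of their union. Since $K'(1)>0$, it preserves each of the four components of this complement.
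\end{proof}

\subsection{Continuation across the imaginary axis}

\begin{cl}\label{extend}
$K$ extends holomorphically to a neighbourhood of $[-i,i]$, with values in $\D$ and non zero derivative.
\end{cl}

\begin{proof}
\textbf{Step 1:} If $\zeta^n\in\Hh$ tends to $\zeta_0\in[-i,i]$, then every limit point of $K(\zeta^n)$ lies in $\D$.

By the symmetries we may assume that $\zeta^n\in\mathcal Q$. After extraction, the iterates $K^j(\zeta^n)$ converge to points $\zeta_j\in\overline{\mathcal Q}$. Suppose that $\zeta_j\notin\D$ for some $j\geq1$. Claim \ref{potential}(c) and \eqref{Keq} exclude $\zeta_j\in(0,r]$, so $\zeta_j\in[0,i]$. Near this point $G$ is bounded. The two fractions in $E$ lie in the same quadrant, so each of them is bounded, and $\zeta_j+\zeta_{j\pm1}\neq0$. Taking real parts in the limit equation gives $\zeta_{j\pm1}\in[0,i]$.

Hence, if $\zeta_1\notin\D$, then $\zeta_j=iy_j$ with $y_j\in[0,1]$ for all $j\geq0$, and
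\begin{equation}\label{imag}
\frac2{y_j+y_{j-1}}+\frac2{y_j+y_{j+1}}=g(y_j)\qquad(j\geq1).
\end{equation}
Since $yg(y)\leq2$, this implies $y_j^2\leq y_{j-1}y_{j+1}$. Two consecutive $y_j$ cannot both vanish, so none of them does. The sequence $\log y_j$ is then convex and bounded above, hence non increasing. By \eqref{imag}, the limit $y$ of $y_j$ is positive and satisfies $yg(y)=2$. So $y=1$, and $\zeta_j=i$ for all $j$.

Choose $N\geq2$ with $2\cos(\pi/N)>2-4V''(\pi/2)$. For $0\leq j\leq N$ write $K^j(\zeta^n)=ie^{-i\omega_j}$. The $\omega_j$ are non zero, tend to $0$, and lie in the quadrant $\re\omega\geq0\geq\im\omega$. We divide them by $\max_j|\omega_j|$, pass to the limit in \eqref{Keq}, and take $\re-\im$. This gives a non zero, non negative solution of
$$o_{j+1}+o_{j-1}=\big(2-4V''(\pi/2)\big)o_j\qquad(0<j<N).$$
Summing against $\sin(\pi j/N)$ gives a contradiction with the choice of $N$.

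\medskip
\textbf{Step 2:} The function
$$S(\zeta)=-\zeta-2\Big(\frac2{\zeta+K(\zeta)}+G(\zeta)\Big)^{-1}$$
is meromorphic on $\D$, and $S\circ K=\mathrm{id}$. By Claim \ref{root}, each point of $\Hh$ has exactly one preimage under $S$. Let $\zeta_0\in[-i,i]$, and let $\zeta_1\in\D$ be a limit point given by Step 1. Then $S(\zeta_1)=\zeta_0$. We have $S'(\zeta_1)\neq0$, since otherwise the points of $\Hh$ close to $\zeta_0$ would have two preimages. The local inverse of $S$ coincides with $K$ on $\Hh$, and it gives the extension.
\end{proof}

\subsection{Proof of Theorem \ref{pin}}

Write $K(e^{ix})=e^{i\varphi(x)}$. The function $\varphi$ is real analytic and increasing on an interval slightly larger than $[0,\pi/2]$. We have $\varphi(\pi/2)<\pi/2$ by Claim \ref{extend}. By the Schwarz lemma, $0<\varphi(x)<x$ for $x>0$, and the iterates of $\varphi$ tend to $0$ geometrically. For $p$ close to $\pi/2$, define a sequence $x^p$ with values in $(0,\pi)$ by
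$$x^p_{-j}=\varphi^j(p),\qquad x^p_j=\pi-\varphi^j(\pi-p)\qquad(j\geq0).$$
By \eqref{Keq} and the symmetries of $V$, we have $\F_j(x^p)=0$ for $j\neq0$. The defect $e(p)=\F_0(x^p)$ satisfies $e(\pi-p)=-e(p)$.

\medskip
\textbf{Step 1:} The function $e$ does not vanish identically near $\pi/2$.

With $\zeta=e^{ip}$, \eqref{EF} gives
$$-2i\,e(p)=\zeta\,E\big(K(\zeta),\zeta,-K(-\zeta)\big).$$
By Claim \ref{extend}, the function $\zeta\mapsto E(K(\zeta),\zeta,-K(-\zeta))$ is holomorphic in a neighbourhood of $[0,i]$. At $\zeta=0$ its two fractions cancel, and its value is $G(0)\neq0$. So it does not vanish identically near $i$.

\medskip
Hence there are $p_-$ and $p_+$, arbitrarily close to $\pi/2$, with $e(p_-)>0>e(p_+)$. We take them so close that $\varphi(p_-)<p_+$ and $\varphi(\pi-p_+)<\pi-p_-$. Since $\varphi$ is increasing,
\begin{equation}\label{order}
x_j^{p_-}<x_{j+1}^{p_+}\qquad\text{for all }j.
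\end{equation}

\textbf{Step 2:} For $p=p_\pm$, let $\mathcal A$ be the linearization of $\F$ at $x^p$. There is a sequence $\psi=\psi^\pm$ such that $\psi_j\to1$ as $|j|\to\infty$ and $\sup_{j\neq0}(\mathcal A\psi)_j<0$.

We work on each of the half lines $j\leq0$ and $j\geq0$. Since $V''(0)<0$, we can take $\psi_j=1$ for large $|j|$. We continue $\psi$ down to $j=0$ by solving the recurrence $(\mathcal A\psi)_j=-1$. The sequence $\partial_px^p$ solves the homogeneous recurrence for $j\neq0$, equals $1$ at $j=0$, and tends to $0$. Subtracting a multiple of it on each half line, we arrange that $\psi_0=0$ on both.

\medskip
\textbf{Conclusion:} For small $\delta>0$ set
$$\underline x_j=x_j^{p_-}-\delta\psi_j^-,\qquad\overline x_j=x_{j+1}^{p_+}+\delta\psi_{j+1}^+.$$
By Taylor's formula and the signs of $e(p_\pm)$, we have $\inf_j\F_j(\underline x)>0>\sup_j\F_j(\overline x)$. By \eqref{order}, and since $\psi^\pm\to1$, we have $\inf_j(\overline x_j-\underline x_j)>0$. The sequences $x^{p_\pm}$ take values in $(0,\pi)$ and have the same limits. So, for small $\delta$, we also have $\sup_j(\overline x_{j\pm1}-\underline x_j)<\pi$ and $[\underline x_0,\overline x_0]\subset[2\delta,\pi-2\delta]$.

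Finally, for $|j|\geq J$ we replace $\underline x_j$ and $\overline x_j$ by their limits. For large $J$ this is a uniformly small change, so all these inequalities persist. Choosing $\delta'$ small completes the proof. \qed

\end{document}
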